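\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotics of the Hitchin metric]{A short proof of the exponential asymptotics of the Hitchin metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
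We give a short proof that the $L^2$ metric on the regular part of the $\mathrm{SU}(2)$ Hitchin moduli space is exponentially close to the semiflat metric. This contains the expansion theorem of Mazzeo, Swoboda, Wei{\ss} and Witt, with all polynomial terms equal to zero. The proof uses no model solutions, no convergence theorem for harmonic metrics and no estimate for a Green operator. Its analytic input is one scalar differential inequality. It also gives the decay exponent predicted by Gaiotto, Moore and Neitzke, in all directions and at all points of the regular locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $\gamma\geq2$, and $\calM$ the moduli space of stable $\mathrm{SL}(2,\CC)$ Higgs bundles $(\delb,\Phi)$ of degree zero on $X$. The self-duality equations endow $\calM$ with a hyperk\"ahler metric $g_{L^2}$ \cite{hi87a}. The Hitchin fibration sends $(\delb,\Phi)$ to the quadratic differential $q=-\det\Phi$. Over the set $\calB'$ of differentials with simple zeroes it is a bundle $\calM'$ of abelian varieties, and $\calM'$ carries a second, explicit hyperk\"ahler metric, the semiflat metric $g_{\sfl}$ \cite{fr99}.

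The group $\RR^+$ acts on $\calM'$ by dilating $\Phi$, and $t=(\int_X|q|)^{1/2}$ is a radial variable for this action. A \emph{closed sector} is a dilation-invariant set $\overline\calW\subset\calM'$ whose slice $\{t=1\}$ is compact. Gaiotto, Moore and Neitzke \cite{gmn13} predicted that $g_{L^2}-g_{\sfl}$ decays exponentially in $t$. The main theorem of Mazzeo, Swoboda, Wei{\ss} and Witt \cite[Theorem 1.2]{msww19} is a convergent expansion
\begin{equation}\label{expansion}
g_{L^2}=g_{\sfl}+\sum_{j=0}^\infty t^{(4-j)/3}G_j+\calO(e^{-\beta t}),
\end{equation}
where the tensors $G_j$ are dilation invariant and $\beta>0$ is uniform in each closed sector. (They state it on the space of limiting configurations, which is identified with $\calM'$ through the underlying Higgs bundle.) Later work showed that the $G_j$ vanish. The purpose of this paper is to prove all of this by a short and direct argument.

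Let $M=M(q)$ be the length of the shortest saddle connection of the flat metric $|q|$, that is, of the shortest nonconstant geodesic segment with both ends at zeroes of $q$. This is a continuous positive function on $\calB'$, and $M(t^2q)=tM(q)$; see \cite[\S3.2]{dn19}.

\begin{theorem}\label{main}
There are an absolute constant $n$ and a constant $C$, depending only on $\gamma$, such that at every point of $\calM'$ where $M\geq10$, and for every tangent vector $v$,
\[
|g_{L^2}(v,v)-g_{\sfl}(v,v)|\leq CM^ne^{-4M}\,g_{\sfl}(v,v).
\]
\end{theorem}

\begin{theorem}\label{expansiontheorem}
Let $\overline\calW$ be a closed sector, and $M_\calW>0$ the minimum of $M$ on its slice $\{t=1\}$. For every $\beta<4M_\calW$,
\[
|g_{L^2}-g_{\sfl}|_{g_{\sfl}}=\calO(e^{-\beta t})\quad\text{as }t\to\infty,
\]
uniformly in $\overline\calW$. In particular, \eqref{expansion} holds with $G_j=0$ for all $j$.
\end{theorem}

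Exponential decay was first proved by Dumas and Neitzke \cite{dn19}, along the Hitchin section and for $\beta<2M_\calW$. Fredrickson \cite{fr20} extended it to all of $\calM'$, using the gluing construction of \cite{msww16}. Mochizuki \cite{mo23} found a different proof, valid in any rank, which is the closest to ours; it has since been adapted to other settings \cite{hhl25,ca26}. He builds approximately harmonic representatives of tangent vectors and corrects them by solving a Poisson equation. This requires a first eigenvalue estimate, as well as the exponential convergence of harmonic metrics to their limit, proved in \cite{ms25}. The horizontal, vertical and mixed products are then evaluated in turn.

In rank two, Mochizuki \cite{mo24} obtained the predicted range $\beta<4M_\calW$ along rays of Higgs bundles which have a symmetric pairing. Along a general ray he obtained it up to an auxiliary term, built from a holomorphic $1$-form $\eta$ on the spectral curve. He bounded this term for $\beta<2M_\calW$ and left open whether it decays at the predicted rate. Proposition~\ref{eta} below shows that $\eta$ does decay at that rate.

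Two observations make our proof short. The first is that tangent vectors need not be put into gauge. The two metrics have the same holomorphic symplectic form $\Omega$, and $\Omega$ can be evaluated on arbitrary representatives. So it suffices to compare their second complex structures. We choose representatives on which these agree \emph{exactly} near the zeroes of $q$. Pythagoras' theorem then bounds the difference of the metrics by integrals over the complement (Lemma~\ref{pythagoras}).

The second is that the harmonic metric need not be compared with its limit. We only need to know that the eigenlines of $\Phi$ are nearly orthogonal, which follows from the maximum principle, and that $\eta$ is small, which then follows from Stokes' theorem.

Several ingredients are borrowed. The local forms in \eqref{local}, the way they are patched in, and the form $\eta$ with its holomorphicity come from \cite{mo23,mo24}, as does the observation that the errors enter quadratically. Following the zeroes of $q$ by local biholomorphisms is an idea from \cite{dn19}. Proposition~\ref{decay} is a rank two form of the asymptotic orthogonality of \cite{mo16}, proved by barriers as in \cite{mi92,dn19}. Lemma~\ref{pythagoras} is a variant of the hypercircle estimate of Prager and Synge \cite{ps47}.

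We recall the two metrics in \S2. The estimates are proved in \S3, the representatives are constructed in \S4, and \S5 combines them.

\section{Preliminaries on the Hitchin system}

\subsection{The Hitchin metric}
Let $(\delb,\Phi)$ be a stable Higgs bundle on the rank two bundle $E$, with trivialized determinant. By \cite{hi87a} there is a unique hermitian metric $h$ of determinant one whose Chern connection $\nabla=\del_h+\delb$ satisfies
\begin{equation}\label{hitchin}
F_\nabla+[\Phi\wedge\Phi^*]=0.
\end{equation}
Adjoints always refer to $h$. On $\fsl(E)$-valued forms, set
\[
D''=\delb+[\Phi\wedge\cdot\,],\qquad D'=\del_h+[\Phi^*\wedge\cdot\,].
\]
We call a smooth $1$-form $\sigma$ with $D''\sigma=0$ a \emph{cocycle}. The tangent space to $\calM$ is the space of cocycles modulo the forms $D''\xi$, and the velocity of a path $(\delb_s,\Phi_s)$ is the class of $\frac{d}{ds}(\delb_s+\Phi_s)$. Define
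\begin{equation}\label{L2}
\begin{gathered}
J\sigma=i(\sigma^{1,0})^*-i(\sigma^{0,1})^*,\qquad
\Omega(\sigma,\tau)=2\int_X\Tr(\sigma\wedge\tau),\\
\langle\sigma,\tau\rangle=\Omega(\sigma,J\tau).
\end{gathered}
\end{equation}
The last expression is the $L^2$ inner product. The map $J$ is an antilinear isometry with $J^2=-1$, and for sections $\xi$,
\begin{equation}\label{JD}
JD''\xi=-iD'\xi^*,\qquad JD'\xi=iD''\xi^*.
\end{equation}

By Stokes' theorem, $\tau$ is a cocycle if and only if $\Omega(D''\xi,\tau)=0$ for all $\xi$. Thus $\Omega$ descends to the tangent space. By Hodge theory, each tangent vector $v$ has a unique representative $\sigma^H$ orthogonal to all $D''\xi$; equivalently, $J\sigma^H$ is also a cocycle. This one condition combines the linearization of \eqref{hitchin} with the Coulomb gauge condition \cite[\S2]{fr20}, and the Hitchin metric is
\[
g_{L^2}(v,v)=\|\sigma^H\|^2.
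\]

\begin{lemma}\label{pythagoras}
Let $\sigma$ and $\tau$ be cocycles, let $v$ be the class of $\sigma$, and put $\delta=J\sigma-\tau$. Then
\[
|g_{L^2}(v,v)-\Omega(\sigma,\tau)|\leq|\Omega(\sigma,\delta)|+\|\delta\|^2.
\]
\end{lemma}

\begin{proof}
Write $\sigma=\sigma^H+D''\xi$, so that $\delta=(J\sigma^H-\tau)+JD''\xi$. The first summand is a cocycle, so it is orthogonal to the second:
\[
\langle J\sigma^H-\tau,JD''\xi\rangle=-\Omega(J\sigma^H-\tau,D''\xi)=0.
\]
Hence $\|D''\xi\|\leq\|\delta\|$. It remains to note that
\[
g_{L^2}(v,v)=\|\sigma\|^2-\|D''\xi\|^2=\Omega(\sigma,\tau)+\Omega(\sigma,\delta)-\|D''\xi\|^2.\qedhere
\]
\end{proof}

\subsection{Spectral data and the semiflat metric}\label{spectral}
The facts recalled here may be found in \cite{hi87a,hi87b} and \cite[\S2]{msww19}. Suppose that the zero set $Z$ of $q$ consists of $4\gamma-4$ simple zeroes. The spectral curve $p\colon S\to X$ is the double cover on which $q=\lambda^2$ for a holomorphic $1$-form $\lambda$. We write $\iota$ for its involution, $X^\times=X\setminus Z$ and $S^\times=p^{-1}(X^\times)$. Near a ramification point we use a coordinate $w$ such that $z=w^2$ is a coordinate on $X$, $q=z\,dz^2$ and $\lambda=w\,dz=2w^2dw$.

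On $S^\times$, put
\[
P=\Phi/\lambda,\qquad\text{so that}\qquad P^2=1,\quad \Tr P=0,\quad D''P=0.
\]
Both $P$ and $\lambda$ are odd under $\iota$. Products of two odd objects, and norms of odd objects, will be regarded as defined on $X^\times$.

The $+1$ eigenline of $P$ extends to a line subbundle $L\subset p^*E$, and the $-1$ eigenline is $\iota^*L$. If $e$ is a local holomorphic frame of $L$, then $e\wedge\iota^*e$ has a simple zero at $w=0$. Fix a square root $\Theta$ of $K_X$. The map $(\delb,\Phi)\mapsto N=L\otimes p^*\Theta$ identifies the fiber of $\calM'$ over $q$ with the Prym variety of $S$. In particular, $N$ has a flat unitary connection, whose holonomy serves as a coordinate on the fiber. A path in $\calM'$ is horizontal if this holonomy is constant.

A tangent vector $v$ to $\calM'$ therefore determines two odd holomorphic $1$-forms $\nu$ and $\mu$ on $S$. The first is $\nu=\dot\lambda=\dot q/2\lambda$. The second is defined by requiring that the holonomy of $N$ around each cycle $c$ have logarithmic derivative $-\int_c(\bar\mu-\mu)$. The map
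\[
v\longmapsto\omega=\nu+\bar\mu
\]
is an isomorphism onto the space $\calH$ of odd complex harmonic $1$-forms on $S$. Put $J\omega=i\bar\nu-i\mu$, as in \eqref{L2}. The semiflat metric is
\begin{equation}\label{sf}
g_{\sfl}(v,v)=\|\omega\|^2:=2\int_S\omega\wedge J\omega=2i\int_S(\nu\wedge\bar\nu+\mu\wedge\bar\mu).
\end{equation}

\begin{remark}
The first term in \eqref{sf} is the special K\"ahler metric $2\int_X|\dot q|^2/|q|$, and the second is the flat metric on the fiber. In \cite[\S2]{msww19} these two terms are written with other constant factors. We follow \cite{dn19,mo23}; the factors in \eqref{sf} are the ones which match the normalization \eqref{L2}.
\end{remark}

We also need the connection of the limiting configuration \cite{msww16}. The flat metric of $N$ and the metric $|q|^{1/2}$ on $\Theta^{-1}$ give a flat metric $k$ on $L|_{S^\times}$, for which $|e|_k^2/|w|$ is smooth and positive at the ramification points. These properties determine $k$ up to a constant, because a bounded harmonic function on $S^\times$ is constant. Since $\lambda$ is a parallel section of $p^*\Theta^2$ over $S^\times$, the holonomies of $k$ and of $N$ agree up to sign.

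The Chern connection of $k\oplus\iota^*k$ descends to a flat connection $\nabla^\infty$ on $E|_{X^\times}$. Its $(0,1)$-part is $\delb$, and $\nabla^\infty P=0$. The induced flat metric on $\det E$ is bounded above and below, hence constant, so $\nabla^\infty$ preserves the trivialization of $\det E$.

\subsection{The flat metric}
Equip $X$ with the metric $|q|$, let $r$ be the distance to $Z$, and put $R=M/2$. We use two standard facts, cf.\ \cite{dn19}. The set $\{r<R\}$ is a disjoint union of disks, each isometric to the disk of radius $R$ about the vertex of a cone of angle $3\pi$. For $x\in X^\times$, the exponential map at $x$ immerses the open Euclidean disk of radius $r(x)$ isometrically in $X^\times$.

From now on $R\geq5$. The letter $C$ denotes constants depending only on $\gamma$, and $A\lesssim B$ means that $A\leq CR^nB$ for some absolute $n$. We use local coordinates $\zeta$ with $d\zeta=\lambda$, and put $\Delta=4\del_\zeta\del_{\bar\zeta}$. Pointwise norms are $|Y|^2=\Tr(YY^*)$ and $|Y_1d\zeta+Y_2d\bar\zeta|^2=|Y_1|^2+|Y_2|^2$.

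Fix a smooth function $\chi_0\colon\RR\to[0,1]$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Set
\[
\chi=\chi_0(r-R),\qquad X'=\{r\geq R-2\}.
\]
Over the disks $\{r<R\}$, every odd holomorphic $1$-form on $S$ has a unique odd primitive.

\begin{lemma}\label{sup}
Let $\nu$ be an odd holomorphic $1$-form on $S$, with odd primitive $a$. Then $|\nu|\lesssim\|\nu\|$ on $X'$, and $|a|\lesssim\|\nu\|$ on $\{R-2\leq r\leq R-1\}$.
\end{lemma}

\begin{proof}
The function $\nu/\lambda$ is holomorphic on $S^\times$. The mean value inequality on unit disks bounds it on the circles $r=R-2$, and the maximum principle extends the bound to $X'$. The value $2a(x)=a(x)-a(\iota x)$ is the integral of $\nu$ along a circular arc of length $3\pi r(x)$.
\end{proof}

\section{Estimates in the exterior region}

\subsection{Orthogonality of the eigenlines}
In the coordinate $\zeta$, equation \eqref{hitchin} reads
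\begin{equation}\label{hitchinlocal}
[\nabla_{\bar\zeta},\nabla_\zeta]=[P,P^*],
\end{equation}
and $D'P=\nabla_\zeta P\,d\zeta-[P,P^*]\,d\bar\zeta$. Put $u=|P|^2-2$. From $P^2=1$ and $\det(PP^*)=1$ we obtain
\begin{equation}\label{algebra}
|P-P^*|^2=2u,\qquad |[P,P^*]|^2=2u(u+4),\qquad \Tr(P\,D'P)=0.
\end{equation}
Since $\nabla_{\bar\zeta}P=0$, we have $\del_\zeta u=\Tr(\nabla_\zeta P\,P^*)$, and \eqref{hitchinlocal} gives $\nabla_{\bar\zeta}\nabla_\zeta P=[[P,P^*],P]$. Therefore
\begin{equation}\label{bochner}
\tfrac14\Delta u=|\nabla_\zeta P|^2+|[P,P^*]|^2=|D'P|^2\geq4|P-P^*|^2.
\end{equation}

\begin{proposition}\label{decay}
We have $|P|\leq C$ on $X'$, and $\int_{X'}|D'P|^2\lesssim e^{-8R}$.
\end{proposition}

\begin{proof}
Write $|P|^2=2\cosh\psi$ with $\psi\geq0$. Then $\psi$ is continuous, and smooth where it is positive. Now $\del_\zeta u$ is the inner product of $\nabla_\zeta P$ with $P$. By \eqref{algebra}, $\nabla_\zeta P$ is orthogonal to $P^*$, and the component of $P$ orthogonal to $P^*$ has squared norm $|P|^2-4/|P|^2$. Hence, where $\psi>0$,
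\[
4\sinh^2\psi\,|\del_\zeta\psi|^2\leq\frac{2\sinh^2\psi}{\cosh\psi}\,|\nabla_\zeta P|^2,
\]
that is, $|\nabla_\zeta P|^2\geq2\cosh\psi\,|\del_\zeta\psi|^2$. Also $|[P,P^*]|^2=8\sinh^2\psi$, and
\[
\tfrac14\Delta u=\tfrac12\sinh\psi\,\Delta\psi+2\cosh\psi\,|\del_\zeta\psi|^2.
\]
Thus \eqref{bochner} implies
\begin{equation}\label{sinh}
\Delta\psi\geq16\sinh\psi\qquad\text{where }\psi>0.
\end{equation}

If $f>0$ satisfies $\Delta f\leq16\sinh f$ on an immersed disk, then by \eqref{sinh}, $\psi-f$ has no positive interior maximum. We use this twice, on disks centered at a point $x$ where $\zeta=0$.

First suppose $r(x)>1$, and take $f=\log\bigl(2/(1-|\zeta|^2)^2\bigr)$ on the unit disk. This blows up at the boundary, and $\Delta f=4e^f\leq16\sinh f$ because $e^f\geq2$. So $\psi(x)\leq\log2$, which proves the first claim.

Next suppose $r(x)\geq2$, and take $f=I_0(4|\zeta|)/I_0(4r(x)-8)$ on the disk of radius $r(x)-2$, where $I_0$ is the modified Bessel function. Then $\Delta f=16f$, and $f=1>\psi$ on the boundary. Since $I_0(y)\sim e^y/\sqrt{2\pi y}$, we get $\psi\leq C\sqrt r\,e^{-4r}$. Consequently $u\lesssim e^{-8R}$ on the annuli $R-3\leq r\leq R-2$.

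Finally, let $\kappa=1-\chi_0(r-R+1)$. This vanishes near $Z$ and equals $1$ on $X'$. Its Laplacian is bounded and is supported in those annuli, which have area at most $CR$. By \eqref{bochner},
\[
4\int_{X'}|D'P|^2\leq\int_X\kappa\,\Delta u=\int_Xu\,\Delta\kappa\lesssim e^{-8R}.\qedhere
\]
\end{proof}

\subsection{The limiting connection}
Define an odd tracefree endomorphism $T$ and an odd $(1,0)$-form $\eta$ on $S^\times$ by
\[
\nabla=\nabla^\infty+\lambda T,\qquad \eta=\tfrac12\Tr(PT)\,\lambda.
\]
Since $\nabla^\infty P=0$, we have $\nabla_\zeta P=[T,P]$. Since $\nabla^\infty$ is flat, \eqref{hitchinlocal} gives $\nabla_{\bar\zeta}T=[P,P^*]$. These two equations, and the identity $PT+TP=\Tr(PT)$ for tracefree $2\times2$ matrices, yield
\begin{equation}\label{T}
D''T=-D'P,\qquad T=(\eta/\lambda)P-\tfrac12P\,\nabla_\zeta P.
\end{equation}

\begin{proposition}\label{eta}
The form $\eta$ extends holomorphically to $S$, and $\|\eta\|\lesssim e^{-8R}$.
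\end{proposition}

\begin{proof}
It is holomorphic on $S^\times$ because $\Tr(P[P,P^*])=0$. Let $e$ be a local holomorphic frame of $L$. As $P$ anticommutes with $\del_hP$, equation \eqref{T} gives
\begin{equation}\label{frame}
\nabla e=(\del\log|e|_k^2+\eta)\,e+y,\qquad\text{where}\quad y=\tfrac12(\del_hP)e,\quad Py=-y.
\end{equation}
Wedge this with $\iota^*e$, which removes $y$. Near a ramification point $\nabla e$ is smooth, $e\wedge\iota^*e$ has a simple zero, and $\del\log|e|_k^2$ has a simple pole. So $\eta$ has at most a simple pole. Its residue vanishes because $\eta$ is odd.

The function $\ell=\log(|e|_h^2/|e|_k^2)$ does not depend on $e$, so it is defined on all of $S^\times$. By \eqref{frame},
\[
\del\ell=\eta+\epsilon,\qquad \epsilon=h(y,e)/|e|_h^2.
\]
From $Pe=e$ and $Py=-y$ we get $2h(y,e)=h((P^*-P)y,e)$. Hence $|\epsilon|\leq|D'P|^2$ by \eqref{bochner}.

Let $a_\eta$ be the odd primitive of $\eta$, and put $\eta_0=\eta-d(\chi a_\eta)$. This form is closed and supported over $X'$, and $|\eta_0|\lesssim\|\eta\|$ by Lemma~\ref{sup}. Applying Stokes' theorem on $S^\times$ and then on $S$,
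\[
0=\int_Sd\ell\wedge\bar\eta_0=\int_S(\eta+\bar\eta+\epsilon+\bar\epsilon)\wedge\bar\eta_0
=\int_S\eta\wedge\bar\eta+\int_S(\epsilon+\bar\epsilon)\wedge\bar\eta_0.
\]
So $\|\eta\|^2\lesssim\|\eta\|\int_{X'}|D'P|^2$, and Proposition~\ref{decay} completes the proof.
\end{proof}

\section{Representatives of tangent vectors}

Let $\omega=\nu+\bar\mu\in\calH$, and let $a$ and $b$ be the odd primitives of $\nu$ and $\mu$. On $X^\times$, define
\begin{equation}\label{sigma}
\sigma_\omega=\omega P+\rho_\omega,\qquad\rho_\omega=D''\bigl(\chi\,(\bar b\,(P^*-P)-aT)\bigr).
\end{equation}
This is $D''$-closed, since $\omega P$ is. Everything in this section is an exact identity.

\begin{lemma}\label{inside}
The form $\sigma_\omega$ extends to a cocycle on $X$, and $J\sigma_\omega=\sigma_{J\omega}$ on $X\setminus X'$.
\end{lemma}

\begin{proof}
On $X\setminus X'$ we have $\chi=1$. Using $D''(\bar bP)=\bar\mu P$ and \eqref{T}, we find that there
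\begin{equation}\label{local}
\sigma_\omega=\nu P+aD'P+D''(\bar bP^*)=D'(aP)+D''\bigl((bP)^*\bigr).
\end{equation}
Since $a$ is odd, $a/w$ is holomorphic in $z$, so $aP=(a/w)\Phi(\del_z)$ is smooth across $Z$. The same is true of $bP$, and this proves the first claim. By \eqref{JD},
\[
J\sigma_\omega=D'(-ibP)+D''\bigl((-iaP)^*\bigr).
\]
This is \eqref{local} for $J\omega$, whose primitives are $-ib$ and $-ia$.
\end{proof}

\begin{proposition}\label{class}
The cocycle $\sigma_\omega$ represents the tangent vector which corresponds to $\omega$ in \S\ref{spectral}.
\end{proposition}

\begin{proof}
We construct a path with that tangent vector and then differentiate it. Let $q_s=q+2s\lambda\nu$, with square root $\lambda_s$. Near each point of $Z$ there is a coordinate $z_s$, smooth in $s$, such that $q_s=z_s\,dz_s^2$. Cutting off the maps $z_s^{-1}\circ z_0$, we obtain diffeomorphisms $\phi_s$ of $X$, with $\phi_0=\mathrm{id}$, which are holomorphic and satisfy $\phi_s^*q_s=q$ on a small neighborhood $U$ of $Z$. They lift to the spectral curves. Let $W=\frac{d}{ds}\phi_s|_{s=0}$. Differentiating $\phi_s^*\lambda_s=\lambda$ gives $\nu+d(\lambda(W))=0$ over $U$. Since $\lambda(W)$ is odd,
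\begin{equation}\label{W}
\lambda(W)=-a\quad\text{over }U.
\end{equation}

Lift $\phi_s$ to a map $\hat\phi_s$ of $E$ by $\nabla$-parallel transport along the curves $s\mapsto\phi_s(x)$. The form
\[
\theta=\bar\mu-\mu-d\bigl(\chi(\bar b-b)\bigr)
\]
is closed, imaginary and odd, and it vanishes over $U$. On $X\setminus\phi_s(Z)$, put
\[
\nabla_s=\hat\phi_{s*}(\nabla^\infty+s\theta P),\qquad P_s=\hat\phi_{s*}P,\qquad
\delb_s=\nabla_s^{0,1},\qquad \Phi_s=\lambda_sP_s.
\]
Then $\nabla_s$ is flat and $P_s$ is parallel, so $\delb_s\Phi_s=0$. On $\phi_s(U)$, the pair $(\delb_s,\Phi_s)$ is just the image of $(\delb,\Phi)$ under $\hat\phi_s$. It therefore extends to a smooth path of Higgs bundles on $X$, with $-\det\Phi_s=q_s$.

The eigenline of $\Phi_s$ is the image of $L$. The image of $k$ is parallel for $\nabla_s$, because $\theta$ is imaginary, and it has the required behavior at the ramification points. By the uniqueness noted in \S\ref{spectral}, it is the flat metric associated to $(\delb_s,\Phi_s)$. So the holonomy of $N$ around a cycle $c$ gets multiplied by $\exp(-s\int_c\theta)$. Since $\theta$ is cohomologous to $\bar\mu-\mu$, the velocity of the path corresponds to $\omega$.

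We compute this velocity on $X^\times$. Over any compact subset, and for small $s$, we can also lift $\phi_s$ by $\nabla^\infty$-parallel transport. That lift preserves $\nabla^\infty$ and $P$, and $\hat\phi_s$ differs from it by a gauge transformation $1-s\xi+\calO(s^2)$, where $\xi=\lambda(W)T$. Hence at $s=0$ we have $\dot\nabla=\theta P+\nabla^\infty\xi$ and $\dot P=[P,\xi]$, and so
\[
\tfrac{d}{ds}(\delb_s+\Phi_s)=(\nu+\theta^{0,1})P+D''\xi=\omega P+D''\bigl(\xi-\chi(\bar b-b)P\bigr).
\]
Subtracting this from \eqref{sigma} leaves $D''$ applied to
\[
\chi\bigl((bP)^*-bP\bigr)-\bigl(\chi a+\lambda(W)\bigr)T.
\]
The first term is smooth on $X$, and the second vanishes near $Z$ by \eqref{W}. Thus the two cocycles have the same class.
\end{proof}

\begin{remark}
The computation of $\dot\nabla$ and $\dot P$ also shows that the variation of the limiting configuration is $((\bar\mu-\mu)P,\nu P)$, up to gauge transformations singular at $Z$. For the metric $k\oplus\iota^*k$, in which $P$ is hermitian, this pair is in Coulomb gauge and has squared norm $\|\omega\|^2$. This recovers the description of $g_{\sfl}$ as a renormalized $L^2$ metric \cite[Theorem 1.1]{msww19}.
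\end{remark}

The next lemma verifies that the two metrics have the same holomorphic symplectic form.

\begin{lemma}\label{symplectic}
For $\omega,\omega'\in\calH$, we have $\Omega(\sigma_\omega,\sigma_{\omega'})=2\int_S\omega\wedge\omega'$.
\end{lemma}

\begin{proof}
By linearity we may treat $\sigma_\nu$ and $\sigma_{\bar\mu}$ separately. Since $\chi\bar bP^*$ is smooth, $\sigma_{\bar\mu}$ has the same class as $\bar\mu_0P$, where $\bar\mu_0=\bar\mu-\delb(\chi\bar b)$ vanishes near $Z$. By \eqref{T} and \eqref{algebra},
\[
\sigma_\nu=\nu P+aY,\qquad Y=\chi D'P-T\,\delb\chi,\qquad \Tr(PY)=-2(\eta/\lambda)\,\delb\chi.
\]
Consideration of types now gives $\Omega(\sigma_{\bar\mu},\sigma_{\bar\mu'})=0$ and
\[
\Omega(\sigma_\nu,\sigma_{\bar\mu'})=4\int_X\nu\wedge\bar\mu_0'=2\int_S\nu\wedge\bar\mu'.
\]
Finally, because $\Tr(Y\wedge Y)=0$,
\[
\Tr(\sigma_\nu\wedge\sigma_{\nu'})=2\,d\chi\wedge(\eta/\lambda)(a'\nu-a\nu').
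\]
At $w=0$, the function $\eta/\lambda$ has at most a double pole, while $a'\nu-a\nu'$ vanishes to at least second order. Their product is thus a holomorphic $1$-form over the disks, and $\Omega(\sigma_\nu,\sigma_{\nu'})=0$ by Stokes' theorem.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{expansiontheorem}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v$ correspond to $\omega$, normalized so that $\|\omega\|=1$. Apply Lemma~\ref{pythagoras} with $\sigma=\sigma_\omega$ and $\tau=\sigma_{J\omega}$. By Proposition~\ref{class}, $\sigma$ represents $v$. By Lemma~\ref{symplectic} and \eqref{sf}, $\Omega(\sigma,\tau)=g_{\sfl}(v,v)$. Hence
\begin{equation}\label{reduction}
|g_{L^2}(v,v)-g_{\sfl}(v,v)|\leq|\Omega(\sigma_\omega,\delta)|+\|\delta\|^2,\qquad\delta=J\sigma_\omega-\sigma_{J\omega}.
\end{equation}
By Lemma~\ref{inside}, $\delta$ vanishes outside $X'$. On $X'$, \eqref{sigma} and \eqref{T} give
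\begin{equation}\label{errors}
\begin{aligned}
\delta&=(J\omega)(P^*-P)+J\rho_\omega-\rho_{J\omega},\\
\rho_\omega&=\delb(\chi\bar b)\,(P^*-P)+\chi\bar b\,D''P^*+\chi a\,D'P-aT\,\delb\chi.
\end{aligned}
\end{equation}

Call an endomorphism-valued function or $1$-form $Y$ over $X'$ \emph{small} if
\[
\int_{X'}\bigl(|Y|^2+|\Tr(PY)|\bigr)\lesssim e^{-8R}.
\]
Smallness is preserved by sums, and by multiplication by scalar functions or forms of size $\lesssim1$. It is also preserved by $J$, in view of \eqref{bochner}, Proposition~\ref{decay} and the inequality
\[
|\Tr(PY^*)|=|\Tr(P^*Y)|\leq|\Tr(PY)|+|P-P^*|\,|Y|.
\]
Each of the four endomorphism-valued factors in \eqref{errors} is small:
\begin{enumerate}[(i)]
\item $D'P$, by Proposition~\ref{decay} and $\Tr(P\,D'P)=0$;
\item $D''P^*$, because it equals $-iJD'P$;
\item $P^*-P$, because $2\Tr(P(P^*-P))=2u=|P^*-P|^2\leq|D'P|^2$;
\item $T\,\delb\chi$, because the support of $d\chi$ has area at most $CR$, and on it
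\[
|T|\lesssim e^{-8R}+|D'P|,\qquad|\Tr(PT)|\lesssim e^{-8R},
\]
by \eqref{T}, Lemma~\ref{sup} and Propositions~\ref{decay} and~\ref{eta}.
\end{enumerate}
The scalar factors have size $\lesssim1$ by Lemma~\ref{sup}. Thus $\rho_\omega$, $\rho_{J\omega}$ and $\delta$ are small. It follows that both $\|\delta\|^2$ and
\[
\Omega(\sigma_\omega,\delta)=2\int_{X'}\omega\wedge\Tr(P\delta)+2\int_{X'}\Tr(\rho_\omega\wedge\delta)
\]
have size $\lesssim e^{-8R}=e^{-4M}$. The theorem now follows from \eqref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expansiontheorem}]
On $\overline\calW$ we have $M\geq tM_\calW$. For large $t$, Theorem~\ref{main} therefore bounds $|g_{L^2}-g_{\sfl}|_{g_{\sfl}}$ by a constant times $(tM_\calW)^ne^{-4tM_\calW}$, and this is $\calO(e^{-\beta t})$.
\end{proof}

In \cite[\S5.2]{msww19} the expansion \eqref{expansion} is also differentiated. The corresponding statement here follows from interior regularity.

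\begin{corollary}
In Theorem~\ref{expansiontheorem}, the same bound holds for all covariant derivatives of $g_{L^2}-g_{\sfl}$ with respect to $g_{\sfl}$.
\end{corollary}

\begin{proof}
Pull both metrics back by the dilation by $t$, which is biholomorphic. Then $g_{\sfl}$ becomes $t^2g_{\mathrm{hor}}+g_{\mathrm{vert}}$, where the summands are the two terms of \eqref{sf}. About each point of the slice $\{t=1\}$ of $\overline\calW$, take centered holomorphic coordinates $(x,y)$, with $x$ pulled back from $\calB'$. On a ball of fixed radius in the coordinates $(tx,y)$, the semiflat metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives.

Fix $\beta<\beta'<4M_\calW$. By Theorem~\ref{main} and the continuity of $M$, the two metrics differ on this ball by $\calO(e^{-\beta't})$. Now $g_{L^2}$ is K\"ahler and Ricci-flat. If such a metric on a ball is uniformly equivalent to the Euclidean metric, then all its derivatives are uniformly bounded on a smaller ball; this is the stationary case of \cite[Corollary 1.2]{sw12}. Interpolating between these bounds and the $\calO(e^{-\beta't})$ bound proves the claim.
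\end{proof}

\end{document}
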